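\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\CC}{\mathbf C}
\newcommand{\FF}{\mathbf F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\gm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}
\title{On the ramification of the eigencurve over weight space.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}
For $p$ a prime number and $N$ a positive integer prime to $p$, the eigencurve
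of tame level $N$ (\cite{CM}, \cite{Buz}) parametrizes the overconvergent
eigenforms of finite slope. It comes with a map to weight space and with an
invertible function $a_p$, the eigenvalue of~$U_p$. An irreducible component is
called ordinary if $|a_p|=1$ on it. Our main result is that, for $p\geq5$, the
normalization of every non-ordinary component is ramified over weight space at
infinitely many points (for $p=5$ we have to assume that the weights are even).
In fact, for every large integer $k$ in the relevant class modulo $p-1$, the
component has a ramification point whose weight is congruent to $k$ modulo
$p^{k/300}$. At these points $U_p$ has a non-trivial Jordan block on the space of
overconvergent forms. Nothing is assumed about $N$ or about the residual Galois
representation.

The ramification points are of interest because they are zeros of the adjoint
$p$-adic $L$-function of Kim and Bella\"\i che (see \cite{Kim} and \cite{Bel2}
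for precise statements). The familiar examples come from dihedral forms: the
weight one points with real multiplication studied in \cite{BD}, which are
ordinary, and the CM points of critical slope \cite{Bel1}, of which there are
none if $N=1$. As far as we know, it was an open question whether a non-ordinary
component has to ramify at all. The closest earlier work is the proof by Liu,
Truong, Xiao and Zhao \cite{LTXZ} of the ghost conjecture of Bergdall and Pollack
\cite{BP}, extended by Wang in~\cite{Wang}. They determine all slopes when
$p\geq11$ and the residual representation is irreducible, but reducible and very
generic at~$p$. We take from \cite{LTXZ} the idea of playing the zeros of minors
of $U_p$ at classical weights against the estimate of Liu, Wan and Xiao
\cite{LWX}. We obtain much less than the full Newton polygon, and this is why we
can do without hypotheses.

The proof compares a Newton polygon with a lower bound for it. We compute certain
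leading minors of a matrix for $U_p$ up to a unit. From this we obtain explicit
functions of the weight that no slope can cross. Near a classical weight these
functions move, and they carry slopes of every non-ordinary component along with
them. But if $da_p/dk$ has no pole above a disc, then the slopes cannot move
above a slightly smaller disc.

Section~\ref{s2} constructs the matrix and Section~\ref{s3} computes its minors.
The functions that cannot be crossed are in Section~\ref{s4}, and the main
theorem is in Section~\ref{s5}. Section~\ref{s6} contains the consequences for
the branch locus and for~$U_p$.

Before starting, we note why the ordinary components must be excluded. By Hida's
theory, such a component comes from a domain that is finite and torsion free over
$\ZZ_p[[w]]$. This extension becomes \'etale after inverting a non-zero element
of $\ZZ_p[[w]]$, and such an element has finitely many zeros. So an ordinary
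component has only finitely many ramification points.

\section{A matrix for $U_p$.}\label{s2}
From now on $p\geq5$. We normalize the valuation by $v(p)=1$, and put
$\rho=1/(p-1)$. Let $\omega$ be the Teichm\"uller character. For $\eps$ in
$\ZZ/(p-1)\ZZ$, let $\cW_\eps$ be the open unit disc of characters $\kappa$ of
$\ZZ_p^*$ that restrict to $\omega^\eps$ on the roots of unity, with coordinate
$w=\kappa(\exp p)-1$. On the disc $v(w)>\rho$ we also use the coordinate $k$
given by
\[
\kappa(x)=\omega(x)^\eps\exp(k\log x),\qquad w=\exp(pk)-1,\qquad v(w)=1+v(k).
\]
An integer $k\geq0$ in the class $\eps$ gives the character $x^k$. We call it a
classical weight, and we let the forms of weight $k+2$ lie above it. We write
$\cD$ for the set of integers $d=k+1$ with $k$ classical. Weights may have
coordinates in any complete extension of~$\CC_p$. In particular Gauss points of
discs are allowed, and topological terms refer to the Berkovich space.

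The slopes of an entire series $\sum c_iT^i$ with $c_0=1$ are the valuations of
its reciprocal roots. An index $i$ is dominant at $\sigma$ if it minimizes
$v(c_i)-i\sigma$. The largest such index is the number of slopes that are at
most~$\sigma$.

Let $N'\geq3$ be a multiple of $N$ that is prime to~$p$. The group
$\Gamma=\Gamma(N')$ is free, so the augmentation ideal $I$ of $\ZZ[\Gamma]$ is a
free left module of finite rank. The subgroup $\Gamma_0=\Gamma\cap\Gamma_0(p)$
has index $p+1$, and conjugation by
$\pi=\left(\begin{smallmatrix}0&-1\\p&0\end{smallmatrix}\right)$ is an involution
$\gamma\mapsto\gamma^\pi$ of it. Choose representatives $g_0=1,g_1,\ldots,g_p$
for $\Gamma_0\backslash\Gamma$, and define an involution of $\ZZ[\Gamma]$ by
$\iota(\gamma g_i)=\gamma^\pi g_i$. It preserves~$I$. We put $P=I\oplus I$ and
$\iota(x,y)=(\iota y,\iota x)$. Then $P$ is free over $\ZZ[\Gamma]$, say of
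rank~$s$. Over $\ZZ[\Gamma_0]$ it has a basis of $t=(p+1)s$ elements that is
permuted by~$\iota$: take the $(x,0)$ and $(0,\iota x)$, with $x$ in a basis
of~$I$.

An integer matrix $\delta=(\delta_{ij})$ with $\det\delta\neq0$,
$p\mid\delta_{21}$ and $p\nmid\delta_{22}$ acts on continuous functions on
$\ZZ_p$ by
\[
(f|\delta)(z)=\kappa(\delta_{21}z+\delta_{22})\,
f\Bigl(\frac{\delta_{11}z+\delta_{12}}{\delta_{21}z+\delta_{22}}\Bigr).
\]
Consider the additive maps $\phi$ from $P$ to such functions for which
$\phi(\gamma x)|\gamma=\phi(x)$ for all $\gamma\in\Gamma_0$. By evaluating on our
basis, we identify them with $t$-tuples of functions. We define an operator on
them by
\[
(\mathcal U\phi)(x)=\sum_{i=1}^p\phi(g_i\iota x)|g_i\pi .
\]
Its $t^2$ entries are $\ZZ$-linear combinations of operators $|\delta$ with
$p\mid\delta_{11}$. Let $M$ be its matrix in the basis formed by the
$\binom zm$ in each of the $t$ places. We call $m$ the degree of such a basis
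element, and write $M_{m,n}$ for any entry whose row and column have degrees $m$
and~$n$. By \cite[Prop.~3.14]{LWX}, which gives this estimate for each
$|\delta$ with $p\mid\delta_{11}$, we have
\begin{equation}\label{halo}
M_{m,n}\in\gm^{\max(0,\,m-\lfloor n/p\rfloor)},\qquad
\gm=(p,w)\subset\ZZ_p[[w]].
\end{equation}
So $F=\det(1-TM)=\sum c_iT^i$ is defined and entire on~$\cW_\eps$. We have
$c_i\in\gm^{\lambda(i)}$, where $\lambda(i)$ is the sum of the first $i$ terms
of the sequence in which each $m-\lfloor m/p\rfloor$, $m\geq0$, is repeated $t$
times.

We need a second basis. Let $E$ be the upper unitriangular matrix that expresses
the $z^n/n!$ in terms of the $\binom zm$. The entries $E_{m,n}$ and
$(E^{-1})_{m,n}$, for one and the same place, are the coefficients of $x^n$ in
$(e^x-1)^m$ and $\log(1+x)^m$. Hence their valuations are at least $-\rho(n-m)$.
Suppose that $v(w)\geq\eta$, with $\rho<\eta\leq1$. For $v(\varpi)=\rho$, the
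$\varpi^m\binom zm$ and the $\varpi^mz^m/m!$ are orthonormal bases of the same
Banach space, on which $\mathcal U$ is compact by~(\ref{halo}). So
$F=\det(1-TU)$, where $U$ is the matrix of $\mathcal U$ in the basis $z^m/m!$.
We have
\begin{equation}\label{K}
U=KE,\qquad K=E^{-1}M,\qquad v(K_{m,n})\geq\eta\,(m-\lfloor n/p\rfloor).
\end{equation}

For an integer $k\geq0$, let $V_k$ be the space of polynomials of degree at most
$k$, on which $\GL_2(\QQ_p)$ acts by the formula above with $\kappa(x)=x^k$. For
additive maps $\phi\colon P\to V_k$ and $g\in\Gamma$ we put
$(\phi|g)(x)=\phi(gx)|g$ and $(W\phi)(x)=\phi(\iota x)|\pi$. If $k$ is classical,
then $\mathcal U$ preserves $\Hom_{\Gamma_0}(P,V_k)=V_k^t$, and on this space
\begin{equation}\label{AL}
\mathcal U=W(\Tr-1),\qquad \Tr\,\phi=\sum_{i=0}^p\phi|g_i .
\end{equation}
Here $\Tr$ is $p+1$ times a projector onto $\Hom_\Gamma(P,V_k)$, which has
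dimension $s(k+1)$. Since $z^m|\pi=\pm p^{k-m}z^{k-m}$, the operator $W$ sends
each basis element of degree $m$ to a multiple of one of degree $k-m$, which we
call its partner. Being partners is a symmetric relation.

\begin{lemma}\label{rank}
Let $d\in\cD$. An $n\times n$ minor of $U$ vanishes at $k=d-1$ to order at least
$n-sd-n'$, where $n'$ is the number of its columns that either have degree at
least $d$, or have their partner among its rows.
\end{lemma}
\begin{proof}
By (\ref{AL}), the other columns form a submatrix of $W\Tr$, extended by zero
rows. So the rank at $k=d-1$ is at most $sd+n'$.
\end{proof}

Let $C$ be a non-ordinary irreducible component, above $\cW_\eps$, of the
eigencurve of tame level $\Gamma_1(N)$. The map $(w,a_p^{-1})$ from $C$ to
$\cW_\eps\times\mathbf G_m$ is finite. Its reduced image is defined by an
irreducible factor $G=1+\cdots$ of the characteristic series of $U_p$ (see
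\cite[\S1.3]{CM} and \cite[\S4]{Con}). We keep the notation $C$ and $G$
throughout.

\begin{proposition}\label{divide}
Let $e$ be the exponent of $\GL_2(\ZZ/N'\ZZ)$. Then $G$ divides
$\prod_{\zeta^e=1}F(\zeta T)$ in the ring of entire series.
\end{proposition}
\begin{proof}
Let $k$ be classical. The diagonal $I\to P$ and the exact sequence
$0\to I\to\ZZ[\Gamma]\to\ZZ\to0$ give a surjection
$\Hom_{\Gamma_0}(P,V_k)\to H^1(\Gamma_0,V_k)$. All these maps commute with
$\Gamma$ and~$\iota$. So $W$ and $\Tr$ induce the action of $\pi$ and the trace
to $\Gamma$ on cohomology.

For $n\geq1$, and $y$ in $\GL_2(\ZZ/N'\ZZ)$ of determinant $p^n$, consider the
integer matrices $\delta$ of determinant $p^n$ with $\delta\equiv y\bmod N'$,
$p\nmid\delta_{11}$ and $p\mid\delta_{21}$. They form one double coset for
$\Gamma_0$, of degree $p^n$, and the associated operators satisfy
$T(n,y)T(n',y')=T(n+n',yy')$. The operator (\ref{AL}) is conjugate under $W$ to
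$T(1,\pi)$, whereas $U_p=T(1,\mathrm{diag}(1,p))$. These two have the same $e$-th
power. By the Eichler--Shimura isomorphism, the product in the statement
therefore vanishes at the reciprocal of each non-zero eigenvalue of $U_p$ on
cusp forms of weight $k+2$ for $\Gamma_1(N)\cap\Gamma_0(p)$. Such forms are
Zariski dense in $C$, by Coleman's theorem that eigenforms of weight $k+2$ and
slope less than $k+1$ are classical \cite{Col}.
\end{proof}

\section{The leading minors.}\label{s3}
Let $j$ be a positive multiple of $p$, and let $A$ be the submatrix of $U$ formed
by the rows and columns of degree less than~$j$. We put
\[
\tau=j-j/p,\qquad\lambda=\lambda(tj)=tj\tau/2,\qquad
\cD_j=\{d\in\cD:(p+1)j/p<d<(p+1)j\}.
\]
The following polynomial is a coefficient of a ghost series in the sense
of~\cite{BP}:
\[
H_j(k)=\prod_{d\in\cD_j}\bigl(p(k+1-d)\bigr)^{m(d)},\qquad
m(d)=s\min\bigl((p+1)j-d,\ pd-(p+1)j\bigr).
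\]

\begin{proposition}\label{minor}
On the disc $v(w)>\rho$, the quotient $\det A/H_j$ is analytic and has constant
valuation~$0$.
\end{proposition}
\begin{proof}
Write $x^+=\max(x,0)$. For $d\in\cD_j$, the number $n'$ of Lemma~\ref{rank} for
$\det A$ is $t(2j-d)^+$, and $tj-sd-t(2j-d)^+=m(d)$. So $h=\det A/H_j$ is
analytic.

Let $b$ be the integer with $1\leq b\leq p-1$ in the class $\eps+1-j$. With $y$
running through the positive integers congruent to $b$ modulo $p-1$, put
\[
S_0(x)=\sum_y(x-y)^+,\qquad S_1(x)=\sum_y(1+v(y))(x-y)^+.
\]
Since $py\equiv y$ modulo $p-1$, we have $S_1(px)-pS_1(x)=S_0(px)$. For $x\geq0$
we have $S_0(x+p-1)-S_0(x)=x+p-1-b$. Hence, for $x$ a positive integer,
\[
S_0(px)-S_0(x)=\tfrac12(p+1)x^2+\bigl(\tfrac12(p-1)-b\bigr)x.
\]
If we extend $m$ by zero outside $\cD_j$, then
\[
m(j+y)=s\bigl((pj-y)^+-(p+1)(j-y)^++p(j/p-y)^+\bigr).
\]
Summing over $y$, without and with the weight $1+v(y)$, we find
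\begin{equation}\label{ghost}
\deg H_j=\lambda,\qquad
v(H_j(j-1))=s\bigl(S_0(pj)-S_0(j)\bigr)
=\tfrac12tj^2+s\bigl(\tfrac12(p-1)-b\bigr)j.
\end{equation}
On a circle $v(w)=\eta$ with $\rho<\eta<1$ we get $v(H_j)=\eta\lambda$, whereas
$v(\det A)\geq\eta\lambda$ by~(\ref{K}). So $v(h)\geq0$ on the whole open disc,
for every~$\eps$. It remains to find one point at which $v(h)=0$.

We take $k=j-1$. The character is then $x^k\chi(x)$, with $\chi=\omega^b$. The
space $M_\chi$ of maps $\phi\colon P\to V_k$ with
$\phi|\gamma=\chi(\gamma_{22})^{-1}\phi$ for $\gamma\in\Gamma_0$ is stable under
$\mathcal U$, and $A$ is the matrix of $\mathcal U$ on it. There we have
$\mathcal U=\chi(-1)WR_\chi$, where
\[
R_\chi\colon M_\chi\to M_{\chi^{-1}},\qquad
R_\chi\phi=\sum_{i=1}^p\chi((g_i)_{21})\,\phi|g_i .
\]
Identify both spaces with $V_k^t$. Then $v(\det W)=tj(j-1)/2$.

If $\chi=1$, then $R_\chi=\Tr-1$ has determinant $\pm p^{sj}$. Thus
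$v(\det A)=tj(j-1)/2+sj$, which is the value in (\ref{ghost}) for $b=p-1$.

If $\chi\neq1$, we claim that $R_{\chi^{-1}}R_\chi=\chi(-1)p$. Indeed, these
operators do not depend on the coset representatives, so we may take ones with
bottom rows $(1,x)$ modulo $p$, $x\in\FF_p$. The coefficient of $\phi|g$ in the
composite is then $\sum_x\chi(g_{21}x-g_{22})$, with $\chi(0)=0$. This is zero
for $g\notin\Gamma_0$, and $\chi(-1)p$ for $g=1$. It follows that the values of
$v(\det A)$ at $k=j-1$, on the discs that correspond to $b$ and to $p-1-b$, have
sum $tj(j-1)+tj=tj^2$. By (\ref{ghost}) the same is true for $v(H_j)$. As
$v(h)\geq0$ on both discs, we get $v(h)=0$ at both points.
\end{proof}

\section{Slopes that cannot be crossed.}\label{s4}
In this section $j$ is a positive multiple of $p$ such that $2j\notin\cD$. Then
$\cD_j$ has $j$ elements greater than $2j$, and $j/p$ elements less than~$2j$. We
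define
\[
\psi_j(k)=\prod_{d\in\cD_j,\ d>2j}p(k+1-d)\ \Big/\prod_{d\in\cD_j,\ d<2j}p(k+1-d),
\qquad\sigma_j(k)=v(\psi_j(k)).
\]
The rational function $\psi_j$ has degree~$\tau$. For $v(k)\geq0$ we write
$v_d=v(k+1-d)$. We say that $j$ is \emph{good} at $k$ if, for both signs and all
integers $x\geq1$,
\begin{equation}\label{good}
\Pi^\pm(x):=\sum_{d\in\cD_j,\ 0<\pm(d-2j)\leq x}v_d\ \leq\ (x-1)/4 .
\end{equation}
We also put $\Pi^\pm(0)=0$.

\begin{proposition}\label{wall}
Suppose either that $v(k)\geq0$ and $j$ is good at $k$, or that $v(w)=1/2$. Then
\[
F(k,T)=(-T)^{tj}\det A(k)\cdot\Phi_k(\psi_j(k)T),
\]
where $\Phi_k(u)$ is a Laurent series with integral coefficients. Its reduction
is non-zero and involves only the $u^i$ with $|i|\leq t$. In the first case this
reduction depends only on the reduction of~$k$.
\end{proposition}
\begin{proof}
Call a basis element low if its degree $m$ is less than $j$, and high otherwise.
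Its depth is $j-1-m$ if it is low, and $m-j$ if it is high. We cut our matrices
into low and high blocks:
\[
U=\begin{pmatrix}A&U_1\\U_2&U_3\end{pmatrix},\qquad
K=\begin{pmatrix}K_0&K_1\\K_2&K_3\end{pmatrix},\qquad
E=\begin{pmatrix}E_0&E_1\\0&E_3\end{pmatrix}.
\]
Put $X=A^{-1}U_1$, $Y=U_2A^{-1}$, $B=\psi_jA^{-1}$ and
$S=\psi_j^{-1}(U_3-YU_1)$. Row operations on $1-TU$ give the stated identity,
with
\begin{equation}\label{Phi}
\Phi_k(u)=\det(1+Z),\qquad Z=\begin{pmatrix}-u^{-1}B&X\\-Y&-uS\end{pmatrix}.
\end{equation}
To be precise, we do this for the finite truncations of $U$ and pass to the
limit. Truncation does not change the remaining entries of~$Z$.

\emph{Sizes of the entries.} Consider a weight with $v(w)=\eta$ and
$\rho<\eta<1$, or else the Gauss point of the disc $v(k)\geq0$, with $\eta=1$.
There $v(\psi_j)=\eta\tau$. By (\ref{K}), the matrix with entries
$w^{\lfloor n/p\rfloor-m}K_{m,n}$ is integral. By Proposition~\ref{minor}, its
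upper left block has an integral inverse. Now
\begin{gather*}
A^{-1}=E_0^{-1}K_0^{-1},\qquad U_3-YU_1=(K_3-K_2K_0^{-1}K_1)E_3,\\
X=E_0^{-1}(E_1+K_0^{-1}K_1E_3),\qquad Y=K_2K_0^{-1}.
\end{gather*}
For $n$ low, respectively high, of depth $a$, the number $\lfloor n/p\rfloor$ is
$j/p-1-\lfloor a/p\rfloor$, respectively $j/p+\lfloor a/p\rfloor$. Since
$\eta/p\leq\rho\leq\eta$, we obtain for the entries with row of depth $a$ and
column of depth~$b$:
\begin{equation}\label{size}
\begin{aligned}
v(B_{a,b})&\geq\eta b-\rho a,&\qquad v(X_{a,b})&\geq-\eta-\rho(a+b),\\
v(Y_{a,b})&\geq\eta+\eta(a+b),& v(S_{a,b})&\geq\eta a-\rho b.
\end{aligned}
\end{equation}

\emph{Poles of the entries.} Up to sign, each entry of $X$, $Y$, $A^{-1}$ and
$U_3-YU_1$ is a minor of $U$ divided by $\det A$. The minor is obtained from $A$
by exchanging a column, by exchanging a row, by deleting a row and a column, or
by adding a row and a column, respectively. By Proposition~\ref{minor}, poles can
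only occur at $k=d-1$ with $d\in\cD_j$, and there the bound of Lemma~\ref{rank}
is exact for $\det A$. So we only have to see how $n$ and $n'$ change.

A low element of depth $a$ has a low partner if and only if $d<2j-a$. A high
element of depth $a$ has a low partner or has degree at least $d$ if and only if
$d\leq2j+a$. Two low, respectively high, elements of depths $a$ and $b$ can only
be partners if $d=2j-1-a-b$, respectively $d=2j+1+a+b$. Write $[\,\cdot\,]$ for
$1$ or $0$, according as a condition holds or not. Taking the factors
$\psi_j^{\pm1}$ into account, we find that the order of the pole is at most
\begin{equation}\label{poles}
\begin{array}{ll}
[2j-a\leq d\leq2j+b]&\text{for }X_{a,b},\\[2pt]
[2j-b\leq d\leq2j+a]&\text{for }Y_{a,b},\\[2pt]
[2j-a\leq d<2j]+[2j-b\leq d<2j]+[d=2j-1-a-b]&\text{for }B_{a,b},\\[2pt]
[2j<d\leq2j+a]+[2j<d\leq2j+b]+[d=2j+1+a+b]&\text{for }S_{a,b}.
\end{array}
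\end{equation}

Let $j$ be good at~$k$. We clear the poles of an entry with factors $k+1-d$, and
apply the maximum principle. This shows that (\ref{size}) holds at $k$, with
$\eta=1$, up to a loss equal to the sum of the $v_d$ with the
multiplicities~(\ref{poles}). By (\ref{good}), the loss is at most $(a+b)/4$ for
$X$ and~$Y$. For $B$ and $S$ it is at most
$\Pi^\pm(\min(a,b))+\Pi^\pm(a+b+1)$. In all cases the loss is zero if $a=b=0$,
and at most $3(a+b)/8-1/8$ otherwise. If $v(w)=1/2$, then (\ref{size}) holds with
$\eta=1/2$ and without loss.

\emph{The determinant.} We expand (\ref{Phi}) as the sum of the principal minors
of $Z$, and each minor as a sum over permutations. Consider one term, and let $D$
be the sum of the depths of its indices. Each index occurs once as a row and once
as a column, and there are as many factors from $X$ as from~$Y$. So the bounds
(\ref{size}) add up to $(\eta-\rho)D$. Suppose that $D>0$. If $\eta=1$, the total
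loss is at most $3D/4-1/8$, and $1-\rho\geq3/4$. If $\eta=1/2$, then
$\eta-\rho\geq1/4$. In both cases the coefficient of our term has valuation at
least~$1/8$.

Suppose that $D=0$. As $2j\notin\cD$, the entries $X_{0,0}$ have no poles at all.
Hence (\ref{size}) for $\eta=1/3$ and the maximum principle give
$v(X_{0,0})\geq-1/3$ at our weight, whereas $v(Y_{0,0})\geq1/2$. So the terms
that involve $X$ have valuation at least~$1/6$. We conclude that $\Phi_k$ is
integral, with the same reduction as
\[
\det(1-u^{-1}B_{0,0})\det(1-uS_{0,0}),
\]
where $B_{0,0}$ and $S_{0,0}$ now denote the integral $t\times t$ blocks of
depth~$0$. Both factors have non-zero reduction. Finally, $(k+2-2j)B_{0,0}$ and
$(k-2j)S_{0,0}$ are analytic and integral on the disc $v(k)\geq0$. The linear
factors are needed only if $2j-1$, respectively $2j+1$, is in $\cD_j$, and then
they are units wherever $j$ is good. This proves the last assertion.
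\end{proof}

\begin{lemma}\label{count}
Let $\sigma$ be a continuous real function on a connected subset of $\cW_\eps$.
If the number of slopes of $F$ that are at most $\sigma$ is constant on this
subset, then the same holds for~$G$. This applies in particular to $\sigma_j$,
on any connected subset of a residue class of the disc $v(k)\geq0$ on which $j$
is good.
\end{lemma}
\begin{proof}
The largest dominant index of an entire series is upper semi-continuous, and
additive in products. By Proposition~\ref{divide}, the indices for $G$ and for
its cofactor have constant sum. Hence both are locally constant. The last
sentence follows from Proposition~\ref{wall}.
\end{proof}

Hattori and Newton \cite[Thm.~1.1]{HN} have shown that a component of finite
degree over weight space is finite over it. As they explain, following
Chenevier, it is then ordinary as soon as its slopes tend to zero near the
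boundary. We can check that condition here.

\begin{corollary}\label{infinite}
The series $G$ is not a polynomial.
\end{corollary}
\begin{proof}
The function $\lambda(i)$ is convex, with increment $\tau$ on both sides of~$tj$.
Put $e_i=\lambda+(i-tj)\tau$, so that $\lambda(i)\geq e_i$. At the Gauss point of
the disc $v(w)\geq\eta$, with $0<\eta<1$, we then have $v(c_i)\geq\eta e_i$.
Equality holds if and only if the coefficient of $w^{e_i}$ in $c_i$ is a unit,
and this condition does not involve~$\eta$. By Propositions~\ref{minor}
and~\ref{wall}, equality holds for some $i$ when $\eta=1/2$. So the indices that
are dominant for $F$ at $\eta\tau$ do not depend on~$\eta$.

Suppose that $G$ is a polynomial, and take $j$ so large that all its slopes for
$\eta=1/2$ are at most $\tau/2$. By Lemma~\ref{count} they are at most $\eta\tau$
for all~$\eta$. By the theorem just quoted, $C$ is finite over $\cW_\eps$. So the
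leading coefficient of $G$ has no zeros, and hence has constant valuation. This
valuation is the sum of the slopes, and letting $\eta$ tend to $0$ shows that it
is zero. Slopes are non-negative, so $C$ is ordinary, contrary to our assumption.
\end{proof}

\section{The main theorem.}\label{s5}
From now on we assume that $\eps$ is even if $p=5$. Let $k_0=d_0-1$ be a large
classical weight, and put $\ell=1+\lfloor\log_p((p+1)d_0)\rfloor$. If
$j\leq d_0$, then $v(d-d_0)<\ell$ for all $d\neq d_0$ in~$\cD_j$. Let $\Delta_r$
be the disc $v(k-k_0)\geq r$, and $\xi_r$ its Gauss point. At $\xi_r$ we have
$v_d=\min(v(d-d_0),r)$. The constants in $O(\cdot)$ depend only on $p$ and~$N$.

\begin{lemma}\label{AP}
There is an arithmetic progression of multiples of $p$, with difference
$O(\ell)$, whose set $J$ of terms in $(0,d_0]$ has the following property. For
$j\in J$ we have $2j\notin\cD$, and $j$ is good at every $k$ such that
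$v_d\leq v(d-d_0)$ for all $d\neq d_0$ in $\cD_j$, and such that
$v_{d_0}\leq|d_0-2j|/10$ if $d_0\in\cD_j$.
\end{lemma}
\begin{proof}
Put $c=p$ if $d_0$ is odd, and $c=(3p+1)/2$ if $d_0$ is even; in the second case
$p\geq7$. The numbers $x_i=(p-1)p^i/2-c$ satisfy $x_1\geq5$, $x_2\geq45$ and
$x_{i+1}\geq5x_i$. Let $\nu\geq2$ be minimal with $x_\nu\geq40\ell$, and put
$q=(p-1)p^\nu$. Choose a multiple $j_0$ of $p$ with $|2j_0-d_0-q/2|\leq p$. If
$2j_0\equiv d_0$ modulo $p-1$, then $d_0$ is even and this absolute value is at
least $(p-1)/2$. Changing $j_0$ by $p$ in the right direction then destroys the
congruence, and leaves the absolute value at most~$c$. Our progression is the
class of $j_0$ modulo~$q/2$.

Let $j\in J$ and $1\leq i\leq\nu$. The $d\in\cD$ with $v(d-d_0)\geq i$ are
$(p-1)p^i$ apart, and their distance to $2j$ is at least~$x_i$. So
$\Pi^\pm(x)=0$ for $x<5$, and $\Pi^\pm(x)\leq1+(x-5)/20\leq(x-1)/4$ for
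$5\leq x<45$. For any $x$, at most $x/x_i$ of these $d$ occur in $\Pi^\pm(x)$.
For $x\geq45$ this gives
\[
\Pi^\pm(x)\leq1+\frac{x-5}{20}+\sum_{i=2}^\nu\frac x{x_i}+\frac{\ell x}{x_\nu}
+\frac x{10}
\leq\frac34+\Bigl(\frac1{20}+\frac1{36}+\frac1{40}+\frac1{10}\Bigr)x
\leq\frac{x-1}4,
\]
where the term $x/10$ accounts for~$d_0$.
\end{proof}

For $j\in J$, counting the $d$ in $\cD_j$ that are congruent to $d_0$ modulo each
power of $p$ gives
\begin{equation}\label{sigma}
\begin{aligned}
\sigma_j(\xi_1)&=\tau+\tau/p+O(1)=(1-p^{-2})j+O(1),\\
\sigma_j(\xi_r)&=\tau+\tau/(p-1)+o_jr+O(\ell)=j+o_jr+O(\ell)\qquad(r\geq\ell).
\end{aligned}
\end{equation}
Here $o_j$ is the order of $\psi_j$ at~$k_0$. It is $1$ if $2j<d_0<(p+1)j$, and
$0$ if $d_0\notin\cD_j$.

Let $\mu_1(r)\leq\mu_2(r)\leq\cdots$ be the slopes of $G$ at~$\xi_r$. By
Corollary~\ref{infinite} there are infinitely many, and they tend to infinity.
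Put $\theta_i=\mu_i(1)/(1-p^{-2})$. These numbers depend on $k_0$ only through
its class modulo~$p$.

\begin{lemma}\label{move}
Let $k_0$ be large enough.
\begin{enumerate}
\item If $0.18\,d_0\leq\theta_i\leq0.45\,d_0$, then
$\mu_i(r)=\theta_i+r+O(\ell)$ for $\ell\leq r\leq d_0/200$.
\item Over $\Delta_\ell$, the series $G$ has a polynomial factor $Q=1+\cdots$ of
degree $n=O(d_0)$, with invertible leading coefficient and with all slopes less
than~$k_0$. Its slopes at $\xi_r$ are $\mu_1(r),\ldots,\mu_n(r)$. We have
$\theta_n\leq d_0$ and $\theta_{n+1}>0.45\,d_0$.
\item There is an $i\leq n$ with $0.18\,d_0\leq\theta_i\leq0.45\,d_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first part, choose $j$ and $j'$ in $J$, both equal to $\theta_i+O(\ell)$,
such that $\sigma_j(\xi_1)<\mu_i(1)\leq\sigma_{j'}(\xi_1)$. Since $p+1\geq6$, we
have $o_j=o_{j'}=1$. By Lemma~\ref{AP}, both are good at the $\xi_r$ with
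$1\leq r\leq d_0/200$. Lemma~\ref{count} gives
$\sigma_j(\xi_r)<\mu_i(r)\leq\sigma_{j'}(\xi_r)$ for these $r$, and we
apply~(\ref{sigma}).

For the second part, let $j$ be the least element of $J$ greater than
$pd_0/(p+1)$. Then $d_0\notin\cD_j$. So $j$ is good on $\Delta_\ell$ and at all
$\xi_r$ with $r\geq1$. On $\Delta_\ell$, the function $\sigma_j$ has a constant
value $\sigma=j+O(\ell)<k_0$. By Lemma~\ref{count}, the number $n$ of slopes of
$G$ that are at most $\sigma_j$ is the same at all these weights. Hence the
coefficient of $T^n$ in $G$ is invertible on $\Delta_\ell$, and Weierstrass
preparation on the disc $|T|\leq p^\sigma$ gives~$Q$.
Propositions~\ref{divide} and~\ref{wall} show that $n\leq et(j+1)$. The
inequalities for $\theta_n$ and $\theta_{n+1}$ follow from
$\mu_n(1)\leq\sigma_j(\xi_1)<\mu_{n+1}(1)$.

For the third part, write $Q=\sum q_iT^i$. Then $\mu_n(r)$ is the maximum of the
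$i^{-1}\log_p|q_{n-i}/q_n|$ at $\xi_r$, so it is a non-increasing function of
$r\geq\ell$. By the first part, $\theta_n$ is not in $[0.18\,d_0,0.45\,d_0]$. Now
fix the class of $k_0$ modulo $p$, and let $\theta_i$ be large. We can choose
$d_0$ in the corresponding class such that $0.4\,d_0\leq\theta_i\leq0.45\,d_0$.
For this choice $i\leq n$, and hence
$\theta_i<\theta_n\leq d_0\leq2.5\,\theta_i$. So each large $\theta_i$ is
followed by a strictly larger one that is at most $2.5\,\theta_i$. As
$0.45=2.5\times0.18$, the interval $[0.18\,d_0,0.45\,d_0]$ contains some
$\theta_i$ for every large $d_0$, and $i\leq n$ by the second part.
\end{proof}

The next lemma is a variant of the theorem of Dwork and Robba \cite{DR} on the
radius of convergence of algebraic functions. Note that the covering is not
assumed to be \'etale.

\begin{lemma}\label{still}
Let $Q=1+\cdots$ be a square free polynomial of degree $n$ over $\Delta_\ell$,
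with invertible leading coefficient, and with all slopes in $[0,h]$ for some
$h\geq1$. Let $a$ be the function $1/T$ on the normalization of the curve $Q=0$.
Let $r_0>\ell$ be irrational, and suppose that $da/dk$ has no pole above
$\Delta_{r_0}$. Then the slopes of $Q$ at $\xi_r$ do not depend on $r$ for
$r>r_0+1+\log_p(n^2h)$.
\end{lemma}
\begin{proof}
We work over $\CC_p$, and put $x=k-k_0$ and $f=a^{-1}da/dx$. Since $r_0$ is
irrational, a point above $\xi_{r_0}$ lies on the skeleton of an annulus. In a
coordinate $y$ on it we have $x=cy^m(1+g)$, with $c$ constant, $|g|<1$ and
$1\leq m\leq n$. The Laurent series $(y/x)\,dx/dy=m+y\,d\log(1+g)/dy$ has
constant term $m$. So its absolute value at our point is at least $|m|\geq1/n$.
As $|y\,da/dy|\leq|a|$, we get $|f|\leq np^{r_0}$ above~$\xi_{r_0}$. The
coefficients of the characteristic polynomial of $f$ have no poles on
$\Delta_{r_0}$. By the maximum principle, the same bound for $|f|$ then holds
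above every $\xi_r$ with $r\geq r_0$.

Fix $\sigma\in[0,h]$, and let $|\cdot|_r$ be the Gauss norm with $|x|=p^{-r}$ and
$|T|=p^\sigma$. Differentiating $Q=\prod(1-a_iT)$, where the $a_i$ are the
conjugates of $a$, we find
\[
|x\,\partial Q/\partial x|_r\leq np^{r_0-r}|Q|_r\qquad(r\geq r_0).
\]
Moreover $\log_p|Q|_r=\sum_i(\sigma-v(a_i))^+$, which lies in $[0,nh]$. Let $r$
be as in the statement, and let $x^mT^i$ be a monomial of $Q$ at which $|Q|_r$ is
attained. Comparing with $|Q|_{r_0}$ shows that $m\leq nh$. The displayed
inequality gives $|m|\leq np^{r_0-r}<1/(nh)$. Hence $m=0$. So $|Q|_r$ is the norm
of $Q(k_0,T)$, and does not depend on~$r$. As $\sigma$ varies, these norms
determine the slopes.
\end{proof}

\begin{theorem}\label{main}
Let $p\geq5$ be prime, let $N$ be prime to $p$, and let $C$ be a non-ordinary
irreducible component, above $\cW_\eps$, of the eigencurve of tame level
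$\Gamma_1(N)$. If $p=5$, assume that $\eps$ is even. Then, for every sufficiently
large classical weight $k_0$ in $\cW_\eps$, the function $da_p/dk$ has a pole at
a point $x$ of the normalization of $C$ with
\[
v(k(x)-k_0)\geq k_0/300\qquad\text{and}\qquad v(a_p(x))<k_0 .
\]
In particular, the weight map is ramified at~$x$.
\end{theorem}
\begin{proof}
Let $Q$ and $i$ be as in parts 2 and 3 of Lemma~\ref{move}. The polynomial $Q$ is
square free, because $G$ defines a reduced curve. Choose an irrational $r_0$
between $d_0/300$ and $d_0/300+1$. Suppose that $da/dk$ has no pole
above~$\Delta_{r_0}$. Since $n=O(d_0)$, Lemma~\ref{still} with $h=k_0$ shows that
$\mu_i(r)$ is constant for $r\geq d_0/250$. But by part 1 of Lemma~\ref{move} we
have
\[
\mu_i(d_0/200)-\mu_i(d_0/250)=d_0/1000+O(\ell)>0 .
\]
So $da/dk$ has a pole above $\Delta_{r_0}$, at a point of slope less than $k_0$
of the normalization of the curve $G=0$. The normalization of $C$ is finite and
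surjective over that curve, and we take for $x$ any point above the pole. Since
$a_p$ is regular at $x$, the differential $dk$ vanishes there.
\end{proof}

\begin{remark}
We have not tried to optimize the constant $1/300$. The restrictions on $p$ come
from the method. Proposition~\ref{wall} uses that $1-\rho\geq3/4$, and
Lemma~\ref{AP} uses that $x_1\geq5$. We prove nothing for $p=2$ and $p=3$.
\end{remark}

\section{Applications.}\label{s6}
We keep the hypotheses of Theorem~\ref{main} on $p$, $N$ and~$\eps$.

\begin{corollary}
An irreducible component of the eigencurve above $\cW_\eps$ is ordinary if and
only if its normalization has finitely many ramification points over weight
space. A non-ordinary component has at least $(1-o(1))h/(p-1)$ ramification
points of slope less than $h$, as $h\to\infty$, and every $k\in\ZZ_p$ is an
accumulation point of its branch locus.
\end{corollary}
\begin{proof}
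The ordinary components were treated in the introduction. For $h$ large, the
discs $v(k-k_0)\geq k_0/300$, with $k_0$ classical and $\sqrt h\leq k_0\leq h$,
are pairwise disjoint. This gives the count. Now let $k\in\ZZ_p$. For $m$ large,
choose a classical $k_0>300m$ with $v(k_0-k)=m$. The point $x$ of
Theorem~\ref{main} then satisfies $v(k(x)-k)=m$.
\end{proof}

\begin{theorem}
Let $x$ be as in Theorem~\ref{main}. Then $U_p$ is not semi-simple on its
generalized eigenspace for $a_p(x)$ in the space of overconvergent forms of tame
level $\Gamma_1(N)$ above the weight~$k(x)$.
\end{theorem}
\begin{proof}
Put $y=k-k(x)$ and $\alpha=a_p(x)$. By Riesz theory (see \cite[\S3]{Buz}) and
Hensel's lemma, the generalized eigenspace is $L/yL$, where $L$ is a finite free
$\CC_p[[y]]$-module with an action of~$U_p$. The expansion of $a_p$ at $x$, which
lies in $\CC_p[[y^{1/m}]]$ for some $m$, is an eigenvalue of $U_p$ on~$L$.
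Suppose that $U_p$ is semi-simple on $L/yL$. Then it is the scalar $\alpha$
there, so $(U_p-\alpha)/y$ is an endomorphism of~$L$. Its eigenvalues are
integral, hence $a_p-\alpha$ is in $y\,\CC_p[[y^{1/m}]]$. But then $da_p/dy$ has
no pole at~$x$.
\end{proof}

\begin{remark}
On classical cusp forms for $\Gamma_1(N)\cap\Gamma_0(p)$ of weight at least two,
$U_p$ is expected to be semi-simple. Our theorem does not contradict this, since
it does not say that $k(x)$ is classical. It does show that, on any disc
$\cW_\eps$ as above that carries a non-ordinary component, semi-simplicity fails
at a weight within distance $p^{-k_0/300}$ of every large classical weight~$k_0$.
\end{remark}

\end{document}
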